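# Superpolynomial lower bounds for unions of polytopes, and low-error pseudorandom generators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that inner product mod 2 requires OR∘AND∘THR circuits of size $\exp(\Omega((\ln n/\ln\ln n)^{3/2}))$, where the threshold gates have arbitrary real weights. To our knowledge this is the first superpolynomial lower bound against this class for a function in P. We also construct a pseudorandom generator with seed length $n^{o(1)}$ that fools intersections of $\mathrm{poly}(n)$ halfspaces with error $1/\mathrm{poly}(n)$. Both results follow from a structure theorem for polytopes in product spaces. Its proof loosely resembles the conditioning and interpolation scheme of Koike's limit theorem for random polytopes.

## 1. Introduction

A THR gate computes a halfspace $\{x:\sum_i w_ix_i>b\}$. An *$m$-polytope* is an intersection of at most $m$ halfspaces. Thus an OR∘AND∘THR circuit computes a union of polytopes. Below, a top MAJ gate is an unweighted threshold gate.

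### Previous results

**Lower bounds.** Exponential lower bounds are known for depth-two threshold circuits in which one layer has small weights [HMPST, Nis93, FKL+]. At depth three, Razborov and Wigderson [RW] obtained a superpolynomial bound when the bottom gates are ANDs.

With threshold gates at the bottom, even OR∘AND∘THR and its dual have remained open. Hansen and Podolskii [HP] studied the dual class and identified it with systems of max-plus polynomial threshold functions. Superpolynomial lower bounds are known for functions in NEXP and NQP [Wil, MW]. For functions in P, the bounds we know of are polynomial:

- $n^{3/2-o(1)}$ gates and $n^{5/2-o(1)}$ wires, by Kane and Williams [KW];
- $n^{2-o(1)}$ leaves for formulas over THR gates, by Kabanets, Koroth, Lu, Myrisiotis and Oliveira [KKL+].

Tomar's recent bounds [Tom] concern different models, namely exact real and modular sums of threshold gates.

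**Generators.** The following seed lengths are known for fooling $m$-polytopes in $\{0,1\}^n$ with error $\varepsilon$.

| Reference | Seed length |
|---|---|
| Gopalan, O'Donnell, Wu, Zuckerman [GOWZ] | $O((m\log(m/\varepsilon)+\log n)\log(m/\varepsilon))$ |
| O'Donnell, Servedio, Tan [OST] | $\mathrm{poly}(\log m,1/\varepsilon)\cdot\log n$ |
| Kabanets et al. [KKL+] | $O(n^{1/2}m^{1/4}\log n\log(n/\varepsilon))$ |

The recent extension [QYZZ] of [OST] is also polynomial in $1/\varepsilon$. For $m=n^2$ and $\varepsilon=1/n$, none of these beats the trivial seed length $n$.

### New results

**Theorem 1.** There is $c>0$ such that the following holds for all large $n$, with
$$M(n)=\exp\big(c(\ln n/\ln\ln n)^{3/2}\big).$$

(a) There is a quadratic polynomial $f:\mathbb F_2^n\to\mathbb F_2$, constructible in polynomial time, such that $|\mathbb E[(-1)^f1_K]|\le 1/M(n)$ for every $M(n)$-polytope $K$.

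(b) Every OR∘AND∘THR, AND∘OR∘THR or MAJ∘AND∘THR circuit computing $\mathrm{IP}_n(x,y)=\sum_{i\le n}x_iy_i \bmod 2$ has at least $M(n)$ gates.

**Theorem 2.** Let $\ell=\max\{3,\ln(mn/\varepsilon)\}$. There is a generator $\mathcal G$ with seed length
$$\exp\big(O((\ell\ln\ell)^{3/4})\big)=(mn/\varepsilon)^{o(1)}$$
such that $\big|\Pr[\mathcal G\in K]-|K|/2^n\big|\le\varepsilon$ for every $m$-polytope $K\subseteq\{0,1\}^n$. It is computable in time polynomial in $n$ and the seed length.

Consequently, for a 0/1 integer program of polynomial size, the fraction of feasible points can be estimated to within $1/\mathrm{poly}(n)$ in deterministic time $2^{n^{o(1)}}$.

We do not obtain an exponential lower bound or a polylogarithmic seed. For constant error, the generator of [OST] remains better.

### The idea

For comparison, Koike's theorem [Koi] for random polytopes rests on two steps.

1. *Conditioning.* Given a suitable σ-field, a mixed-normal law is Gaussian again. Gaussian anti-concentration therefore applies, although the covariance and the facets are random.
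2. *Interpolation.* An exact formula expresses the error through iterated derivatives. Their $\ell_1$ norms depend only polylogarithmically on the number of facets, by estimates of [CCK, DZ].

Our argument loosely resembles both steps, without using any theorem of [Koi]. We condition on boxes, inside which the measure is again a product measure. We interpolate with iterated differences, controlled by an $\ell_1$ bound (Lemma 4). A new resampling inequality (Lemma 5) plays a role comparable to that of Gaussian anti-concentration.

In outline, write $K$ as the complement of $V_1\cup\dots\cup V_m$, and track the potential $\sum_j\Pr[V_j]$. Suppose that $x\in V_j$, and resample a small random set of coordinates. Lemma 5 says that $V_j$ then typically has noticeable conditional probability, unless a resampled coordinate held an exceptional value. Lemma 4 removes the exceptional values. A greedy cover then reduces the potential by a large factor, and we repeat the argument inside boxes.

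Several other ingredients have precedents. Treating exceptional coordinates as a CNF follows [OST], and Lemma 4 is a simple relative of Håstad's switching lemma [Hås]. Lemma 5 is related in spirit to the noise resistance of biased halfspaces [KK]. The quantile grid resembles the monotone rounding of [MZ]. The generator uses the squaring argument of Bazzi and Razborov [Baz, Raz], iterated restrictions [AW], and recursion over large alphabets as in [GKM].

## 2. Product spaces and grids

A *product space* is a product $\Omega=\prod_{i\in I}\Omega_i$ of finitely many nonempty finite sets, with the uniform measure $\mu$. A *box* is a product of subsets. A *grid* is a product of partitions, and its boxes are called *cells*.

From now on, a *halfspace* is any set
$$\Big\{x\in\Omega:\sum_i\phi_i(x_i)>b\Big\},\qquad \phi_i:\Omega_i\to\mathbb R .$$
Halfspaces are closed under complementation, fixing coordinates, and restriction to a box. The intersection of a halfspace with a box is also a halfspace: give the excluded values very negative scores. For a list of halfspaces $\mathcal V=(V_1,\dots,V_m)$, put
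$$K(\mathcal V)=\Omega\setminus\bigcup_jV_j,\qquad \Phi(\mathcal V)=\sum_j\mu(V_j).$$

A *$p$-random subset* contains each element independently with probability $p$. We use the inequalities of Bernstein, Berry–Esseen and Harris. We also use the following Chernoff bounds for a sum $\Sigma$ of independent $[0,1]$-valued variables:

- If $\mathbb E\Sigma\le a$, then $\Pr[\Sigma\ge 2a]\le e^{-a/3}$ and $\Pr[\Sigma\ge6a]\le2^{-6a}$.
- If $\mathbb E\Sigma\ge a$, then $\Pr[\Sigma\le a/2]\le e^{-a/8}$.

**Lemma 3.** Let $\Omega$ have at most $n$ coordinates, where $n\ge1$.

(a) For every halfspace $V$ and integer $M\ge1$, there is a grid with at most $2M-1$ parts per coordinate such that the cells on which $1_V$ is nonconstant have total measure at most $2n/M$.

(b) For every list $\mathcal V$ and $0<\delta<1$, there is a grid with at most $(5n/\delta^2)^{1/\delta}$ parts per coordinate, and a family of its cells whose union $U$ satisfies
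$$K(\mathcal V)\subseteq U,\qquad \mu(V_j\cap U)\le2\delta\quad\text{for all }j.$$

*Proof.* (a) Represent $\phi_i(x_i)$ as $\psi_i(\xi_i)$, where the $\xi_i$ are independent and uniform on $[0,1]$ and $\psi_i$ is nondecreasing. Extend $\psi_i$ by its endpoint values outside $[0,1]$. Partition $\mathbb R$ into the points $\psi_i(a/M)$, $1\le a<M$, and the complementary open intervals. Pull this partition back to $\Omega_i$.

All values of $\phi_i$ on the part containing $x_i$ lie between $\psi_i(\xi_i-1/M)$ and $\psi_i(\xi_i+1/M)$. Let $g(\xi)=1\{\sum_i\psi_i(\xi_i)>b\}$, which is nondecreasing. The nonconstant cells have measure at most
$$\mathbb E g(\xi+\mathbf 1/M)-\mathbb Eg(\xi-\mathbf 1/M).$$
The total variation distance between the two shifted vectors is at most $2n/M$.

(b) Choose halfspaces from $\mathcal V$ greedily, as long as some choice adds more than $\delta$ to the measure of their union $D$. At most $1/\delta$ are chosen, and at the end $\mu(V_j\setminus D)\le\delta$ for all $j$.

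Apply (a) to each chosen halfspace with $M=\lceil2n/\delta^2\rceil$, and take the common refinement. Keep the cells that are not contained in any chosen halfspace. Their union $U$ contains $K(\mathcal V)$, and $\mu(U\cap D)\le\delta^{-1}\delta^2=\delta$. ∎

## 3. An interpolation formula

Let the index set $I$ be partitioned into $N$ *rows*, some of which may be empty. For $S\subseteq I$ and $J\subseteq[N]$, let $S_J$ be $S$ with the rows in $J$ deleted.

**Lemma 4.** Let $t\ge1$. There are integers $c_J$, indexed by the sets $J\subseteq[N]$ with $|J|\le t$ and depending only on $N$ and $t$, with the following properties. Both the number of indices $J$ and $\sum_J|c_J|$ are at most $(3N)^t$.

Moreover, let $H_1,\dots,H_k\subseteq I$ have size at most $h$, where $k\ge0$ and $1\le h\le Q/2$. For $D\subseteq I$, let $G(D)$ be the indicator that $D$ meets every $H_j$. If $S$ is a $(1/Q)$-random subset of $I$, then
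$$G(\emptyset)=\sum_{|J|\le t}c_J\,G(S_J)$$
with probability at least $1-(2h/Q)^t$.

*Proof.* View $G$ as a multilinear polynomial in the indicators $\xi_i=1\{i\in D\}$:
$$G=\sum_{A\subseteq I}\partial_AG\prod_{i\in A}\xi_i .$$
The coefficients $\partial_AG$ are the iterated differences of $G$ at $\emptyset$, so they are integers. Put $\rho=1/(2h)$. We claim that
$$\sum_A|\partial_AG|\,\rho^{|A|}\le1. \tag{1}$$

The left side is a submultiplicative norm on multilinear polynomials. We induct on $k$. For $k=0$ we have $G=1$. Otherwise write $H_1=\{i_1,\dots,i_{h'}\}$ and split according to the first element of $H_1$ that lies in $D$:
$$G=\sum_{r\le h'}\xi_{i_r}\prod_{r'<r}(1-\xi_{i_{r'}})\,G_r .$$
Each $G_r$ is a function of the same kind, with fewer sets. So the norm of $G$ is at most
$$\sum_{r\le h'}\rho(1+\rho)^{r-1}\le e^{1/2}-1<1.$$
This proves (1).

By (1), the probability that $S$ contains a set $A$ with $|A|>t$ and $\partial_AG\ne0$ is at most
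$$\sum_{|A|>t}|\partial_AG|\,Q^{-|A|}\le(2h/Q)^t.$$
If there is no such $A$, then $g(J)=G(S_J)$ has degree at most $t$ in the indicators of $J$. Möbius inversion then gives
$$G(\emptyset)=g([N])=\sum_{A\subseteq[N],\,|A|\le t}\ \sum_{J\subseteq A}(-1)^{|A\setminus J|}g(J).$$
There are at most $(2N+1)^t$ pairs $(A,J)$. Collecting terms defines the $c_J$. ∎

## 4. A resampling inequality

**Lemma 5.** There are absolute integer constants $C_1,C_2\ge1$ with the following property. Let $2\le L\le\Lambda\le Q$ be integers, with $Q$ a power of two. Let $(Y_i)_{i\in I}$ be independent, finitely valued real random variables. Suppose that $|I|\le e^\Lambda$ and that $I$ is partitioned into $N$ rows.

Then there are sets $\mathcal H_i\subseteq\mathbb R$ of *exceptional values* with
$$\sum_i\Pr[Y_i\in\mathcal H_i]\le C_1N\Lambda^2$$
such that the following holds for every union of rows $I'$. For all outcomes $y$ of $Y$ outside a set of probability $e^{-\Lambda}$, a $(1/Q)$-random subset $S\subseteq I'$ satisfies
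$$\Pr_S\Big[\,y_i\notin\mathcal H_i\text{ for all }i\in S,\ \text{ and }\ \Pr_Y\Big[\sum_{i\in S}Y_i\ge\sum_{i\in S}y_i\Big]<\Lambda^{-C_2L}\Big]\le e^{-L}.$$

*Proof.* By translation, assume that each $Y_i$ has median $0$.

By Berry–Esseen there is an absolute constant $v_*\ge1$ such that a sum of independent centered variables, each bounded by $2$ and with total variance at least $v_*$, is at least $1$ with probability at least $1/3$. Put
$$\alpha=\frac1{16(v_*+1)},\quad A=\lambda L,\quad b=12A,\quad \Gamma=100(12\lambda\Lambda)^2,\quad Q=2^q,$$
where $\lambda$ is a sufficiently large absolute integer. Note that $\Gamma\ge100b^2$.

**Step 1: exceptional values.** Let $\tau_i(u)=\Pr[Y_i\ge u]$. For $H\subseteq I$ and an integer $d\ge0$, put
$$\pi_{H,d}(u)=\sum_{i\in H}\min\{1,2^d\tau_i(u)\}.$$
For $i\in H$, call the pair $(i,u)$ *$d$-rare in $H$* if $\tau_i(u)\le2^{-d}$ and $\pi_{H,d}(u)\le Q\Gamma$. We claim that
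$$\sum_{i\in H}\Pr[(i,Y_i)\text{ is $d$-rare in }H]\le2^{-d}Q\Gamma. \tag{2}$$
Let $u_0$ be the least value taken by any of the variables that satisfies $\pi_{H,d}(u_0)\le Q\Gamma$. If there is none, the sum is zero. Otherwise, since $\Pr[\tau_i(Y_i)\le2^{-d}]\le2^{-d}$, the $i$-th term is at most $\min\{2^{-d},\tau_i(u_0)\}$. Summing gives (2).

Let $\mathcal H_i$ consist of the values $u$ for which $(i,u)$ is $q$-rare in the row of $i$. By (2), the expected number of exceptional values is at most $N\Gamma$, as required.

Now fix $I'$. All indices below lie in $I'$. If $y_i\notin\mathcal H_i$, then $(i,y_i)$ is not $q$-rare in $I'$, because $\pi_{H,q}$ increases with $H$. In this case let $d_i\in[0,q]$ be the least $d$ for which $(i,y_i)$ is not $d$-rare in $I'$. If $y_i\in\mathcal H_i$, put $d_i=0$.

**Step 2: a truncation scale.** If $\sum_i\Pr[Y_i\ne0]\ge QA$, choose $\sigma>0$ by continuity so that the numbers
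$$v_i=\mathbb E\min\{1,Y_i^2/\sigma^2\}$$
sum to $QA$. Put $\eta(u)=\max\{-1,\min\{1,u/\sigma\}\}$.

Otherwise put $\sigma=0$, $\eta\equiv0$ and $v_i=\Pr[Y_i\ne0]$. In both cases,
$$\sum_iv_i\le QA,\qquad \Pr[|Y_i|>\sigma]\le v_i,\qquad \sigma\eta(u)+(u-\sigma)_+=\max\{u,-\sigma\}. \tag{3}$$
Write $\zeta_i=\eta(y_i)-\mathbb E\eta(Y_i)$, so that $|\zeta_i|\le2$.

**Step 3: typical outcomes.** We require $y$ to satisfy:

- (a) $\#\{i:d_i=d\}\le12\cdot2^{-d}Q\Gamma$ for every $1\le d\le q$;
- (b) $\#\{i:y_i>\sigma\}\le6QA$;
- (c) $\sum_i\zeta_i\le\alpha QA$ and $\sum_i\zeta_i^2\le6QA$.

If $d_i=d\ge1$, then $(i,y_i)$ is $(d-1)$-rare in $I'$. So by (2) and Chernoff, (a) fails with probability at most
$$\sum_{d=1}^q2^{-12\Gamma2^{q-d}}\le2^{1-12\Gamma}.$$
By (3), Chernoff and Bernstein, (b) or (c) fails with probability at most $3e^{-\alpha^2QA/4}$. Since $Q\ge\Lambda$, the total is at most $e^{-\Lambda}$ for large $\lambda$.

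**Step 4: typical subsets.** Fix such a $y$, and let $S^+=\{i\in S:y_i>\sigma\}$. Choose a positive integer $d_*=O(\ln\Gamma)$ with $12\Gamma\sum_{d>d_*}(\sqrt e/2)^d\le1$. We require $S$ to satisfy:

1. $\sum_{i\in S}v_i\le2A$, and also $\sum_{i\in S}v_i\ge A/2$ if $\sigma>0$.
2. $\sum_{i\in S}\zeta_i\le2\alpha A$.
3. $|S^+|\le b$.
4. $\sum_{i\in S,\ d_i>d_*}d_i\le2A$.
5. $\pi_{S,d_i}(y_i)\ge\Gamma/2$ for every $i\in I'$ with $\pi_{I',d_i}(y_i)>Q\Gamma$.

By Chernoff, conditions 1, 3 and 5 fail with probabilities at most $2e^{-A/8}$, $e^{-2A}$ and $e^{\Lambda-\Gamma/8}$, respectively. By (c) and Bernstein, condition 2 fails with probability at most $e^{-\alpha^2A/14}$. By (a),
$$\mathbb E_S\exp\Big(\frac12\sum_{i\in S,\ d_i>d_*}d_i\Big)\le\exp\Big(\frac1Q\sum_{i:\,d_i>d_*}e^{d_i/2}\Big)\le e,$$
so condition 4 fails with probability at most $e^{1-A}$. The total is at most $e^{-L}$ for large $\lambda$.

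**Step 5: three increasing events.** Fix $S$ satisfying conditions 1–5, with $y_i\notin\mathcal H_i$ for all $i\in S$. Define
$$E_1=\{Y_i\ge-\sigma\text{ for all }i\in S\},\qquad E_2=\Big\{\sum_{S}\eta(Y_i)\ge\sum_S\eta(y_i)\Big\},$$
$$E_3=\Big\{\sum_S(Y_i-\sigma)_+\ge\sum_S(y_i-\sigma)_+\Big\}.$$
By (3), these events together imply $\sum_SY_i\ge\sum_Sy_i$. We bound the probability of each.

*The event $E_1$.* We have $\Pr[Y_i<-\sigma]\le\min\{1/2,v_i\}$, and $1-p\ge4^{-p}$ for $0\le p\le1/2$. Hence $\Pr[E_1]\ge4^{-2A}$.

*The event $E_2$.* It is certain if $\sigma=0$, so suppose that $\sigma>0$. Since $\eta(Y_i)$ has median zero, Cauchy–Schwarz gives $(\mathbb E\eta(Y_i))^2\le v_i/2$. Thus the variances of the $\eta(Y_i)$, $i\in S$, are each at most $1$, and their sum lies in $[A/4,2A]$.

Split $S$ greedily into groups of variance at least $v_*$, merging any remainder into the last group. The number of groups lies between $2\alpha A$ and $2A$. If the centered sum of every group is at least $1$, then $E_2$ holds by condition 2. Hence $\Pr[E_2]\ge3^{-2A}$.

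*The event $E_3$.* We find disjoint sets $T_i\subseteq S$, for $i\in S^+$, with $\pi_{T_i,d_i}(y_i)\ge1$. If $\tau_i(y_i)>2^{-d_i}$, take $T_i=\{i\}$.

For every other $i\in S^+$, condition 5 applies, because $(i,y_i)$ is not $d_i$-rare. Assign each element of $S\setminus S^+$ independently to a uniformly random member of $S^+$. For these other indices, let $T_i$ be the set assigned to $i$. Then $\pi_{T_i,d_i}(y_i)$ has mean at least $(\Gamma/2-b)/b\ge49b$. It is therefore below $1$ with probability at most $e^{-6b}<1/b$, so some assignment works for all $i$.

For each $i\in S^+$ we now have
$$\Pr\Big[\max_{k\in T_i}Y_k\ge y_i\Big]\ge1-\exp(-2^{-d_i})\ge2^{-d_i-1}.$$
These events are independent, and together they imply $E_3$. Conditions 3 and 4 give $\Pr[E_3]\ge2^{-b(d_*+1)-2A}$.

All three events are increasing in $Y$. Harris's inequality yields
$$\Pr[E_1\cap E_2\cap E_3]\ge\exp(-O(L\ln\Lambda)).\qquad∎$$

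## 5. The structure theorem

Given integers $N,R,t\ge2$, define
$$W=(3N)^t,\quad Z=W^R,\quad L=\lceil6\ln W\rceil,\quad\Lambda=\lceil6\ln Z\rceil,\quad h=6C_1N\Lambda^2 .$$
Let $Q$ be the least power of two that is at least $2h(3N)^{5R}$. Put
$$\gamma=\Lambda^{-C_2L},\qquad\delta=\gamma e^{-L}/2,\qquad B=\lceil\delta^{-1}\log_2(5Z/\delta^2)\rceil .$$
Then $e^{-\Lambda}\le Z^{-6}$ and $(2h/Q)^t\le Z^{-5}$. Also,
$$\ln Q=O(R\ln N+\ln\Lambda),\qquad \ln B=O(t\ln N\ln\Lambda). \tag{4}$$

For $X\subseteq I$, let $w(X)$ be the largest number of elements of $X$ in one row. For $F:\Omega\to\mathbb R$, let $\|F\|_X$ be the least number $a$ with the following property. After any fixing of the coordinates outside $X$, the function $F$ is a linear combination of box indicators whose coefficients have absolute sum at most $a$. This norm is submultiplicative, because an intersection of boxes is a box.

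**Theorem 6.** Let $I$ have $N$ rows, with $|I|\le Z$ and $|\Omega_i|\le2^s$ for all $i$. Let $K\subseteq\Omega$ be a $Z$-polytope. There are functions $F_X$, for $X\subseteq I$, such that
$$\|F_X\|_X\le Z\cdot2^{R(t\,w(X)\,s+B|X|)}$$
and, when $X$ is a $Q^{-R}$-random subset,
$$\mathbb E_X\mathbb E_x\,(F_X(x)-1_K(x))^2\le16/Z.$$

*Proof.* **One round.** Let $\mathcal V$ be a list of at most $Z$ halfspaces $V_j=\{\sum_i\phi_{ij}(x_i)>b_j\}$. For each $j$, apply Lemma 5 to the variables $\phi_{ij}(x_i)$, obtaining sets $\mathcal H_{ij}$. Put
$$H_j(x)=\{i:\phi_{ij}(x_i)\in\mathcal H_{ij}\}.$$
Let $S$ be a $(1/Q)$-random subset of $I$. For $|J|\le t$, let $\mathcal V_{S,J}$ be the list of sets
$$V_{j,S,J}=\{x\in V_j:H_j(x)\cap S_J=\emptyset\}.$$
Each is the intersection of a halfspace with a box, and so is a halfspace.

By Chernoff, $|H_j(x)|\le h$ for all $j$, except with probability $Z2^{-h}\le Z^{-5}$. For such an $x$, apply Lemma 4 to the sets $H_j(x)$ with $x\in V_j$. Here $G(\emptyset)=1_{K(\mathcal V)}(x)$ and $G(S_J)=1_{K(\mathcal V_{S,J})}(x)$. Hence
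$$\Pr_{S,x}\Big[1_{K(\mathcal V)}(x)\ne\sum_Jc_J1_{K(\mathcal V_{S,J})}(x)\Big]\le2Z^{-5}. \tag{5}$$

Fix $S$, $J$ and the values $z$ of the coordinates outside $S_J$. Apply Lemma 3(b) to the restriction of $\mathcal V_{S,J}$. This gives a family $\mathcal C(S,J,z)$ of cells in $\prod_{i\in S_J}\Omega_i$, from a grid with at most $2^B$ parts per coordinate. Each cell $C$ is itself a product space. Let $\mathcal V_{S,J,z,C}$ be the list restricted to $C$. We claim that for each $J$,
$$\mathbb E_{S,z}\sum_{C\in\mathcal C(S,J,z)}\mu(C)\,\Phi(\mathcal V_{S,J,z,C})\le2e^{-L}\Phi(\mathcal V)+Z^{-5}. \tag{6}$$

Let $p_j=\mu(V_j\mid z)$. The contribution of $j$ to the inner sum is at most
$$\min\{2\delta,\ \mu(V_{j,S,J}\mid z)\}\le\frac{2\delta}{\gamma}\,p_j+\mu(V_{j,S,J}\mid z)\,1\{p_j<\gamma\}.$$
The first term has expectation $e^{-L}\mu(V_j)$. The second has expectation $\Pr_{S,x}[x\in V_{j,S,J},\ p_j<\gamma]$.

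If $x\in V_j$, any resampling of $x_{S_J}$ that does not decrease $\sum_{i\in S_J}\phi_{ij}(x_i)$ stays in $V_j$. So Lemma 5, with $I'$ the union of the rows outside $J$, bounds the second expectation by $e^{-L}\mu(V_j)+e^{-\Lambda}$. Summing over $j$ proves (6).

**Iteration.** Fix all the choices above by a deterministic rule. Let $X_1,\dots,X_R$ be independent $(1/Q)$-random subsets of the original index set. For a list $\mathcal V$ on a product space whose index set $I$ is a subset of the original one, define $F_0[\mathcal V]=1$ and
$$F_r[\mathcal V](x)=\sum_{|J|\le t}c_J\sum_{C\in\mathcal C(S,J,z)}1_C(x_{S_J})\,F_{r-1}[\mathcal V_{S,J,z,C}](x_{S_J}).$$
Here $S=X_r\cap I$ and $z=x_{I\setminus S_J}$. The recursive calls use only $X_1,\dots,X_{r-1}$ as fresh randomness. The cells are disjoint, so $|F_r|\le W^r$.

Let $e_r(\mathcal V)=\Pr[F_r[\mathcal V]\ne1_{K(\mathcal V)}]$, the probability being over $x$ and the random sets. We claim that
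$$e_r(\mathcal V)\le W^{-4r}\Phi(\mathcal V)+3(2W)^rZ^{-5}. \tag{7}$$
For $r=0$ this is a union bound. For $r\ge1$, recall that $1_{K(\mathcal V_{S,J})}$ vanishes outside the retained cells. An error therefore requires either the event in (5) or an error in a recursive call. There are at most $W$ sets $J$, so (5), (6) and induction give
$$e_r\le2Z^{-5}+W\Big[W^{-4(r-1)}\big(2e^{-L}\Phi+Z^{-5}\big)+3(2W)^{r-1}Z^{-5}\Big].$$
Since $2We^{-L}\le W^{-4}$, this proves (7).

For the original polytope we have $\Phi\le Z$, and $(2W)^R\le Z^2$. So $e_R\le4Z^{-3}$. Since $|F_R-1_K|\le2Z$, the mean squared error is at most $16/Z$.

**The norm.** Let $X=X_1\cap\dots\cap X_R$, and fix all coordinates outside $X$. Consider one round and one set $J$.

The only unfixed coordinates of $z$ lie in $X$ and in the rows $J$. So $z$ has at most $2^{t\,w(X)\,s}$ possible values, and prescribing its value is a box condition. For each $z$, at most $2^{B|X|}$ cells are consistent with the fixed coordinates. Each round therefore multiplies the norm by at most $W2^{t\,w(X)\,s+B|X|}$.

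Finally, for each $X$, choose the tuple $(X_1,\dots,X_R)$ with intersection $X$ that has the least mean squared error. Let $F_X$ be the resulting function. ∎

## 6. Proof of Theorem 1

Let $R$ be large. Take $t=\lceil R^2/\ln R\rceil$ and $N=96Rt$. Let every row have $8\Lambda Q^R$ elements, and put $s=24RB$. By (4),
$$\ln Z=\Theta(R^3),\qquad\ln(s|I|)=O(R^2\ln R). \tag{8}$$
In particular $|I|\le Z$. Also $2^s\ge Z^{24}$, since $B\ge\log_2Z$.

Identify $\{0,1\}^s$ linearly with $\mathbb F_{2^s}$. Choose distinct elements $a_i\in\mathbb F_{2^s}$ for $i\in I$, and define
$$f(x)=\operatorname{Tr}\sum_{i<k}\frac{x_ix_k}{a_i+a_k},\qquad x\in\mathbb F_{2^s}^{\,I}.$$
This is a quadratic form over $\mathbb F_2$ in $s|I|$ bits, and it can be constructed in time polynomial in $s|I|$. Put $\chi=(-1)^f$.

**Correlation with boxes.** Let $|X|\ge2$, and fix the coordinates outside $X$. Split $X=X'\sqcup X''$ with $|X'|=\lfloor|X|/2\rfloor$. Then $f$ is the sum of a function of $x'=x_{X'}$, a function of $x''=x_{X''}$, and a bilinear form $\beta(x',x'')$.

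The Cauchy matrix $(1/(a_i+a_k))_{i\in X',\,k\in X''}$ has full row rank, and the trace form is nondegenerate. So $\beta(x',\cdot)$ is nonzero whenever $x'\ne0$. For functions $g',g''$ bounded by $1$, Cauchy–Schwarz and orthogonality give Lindsey's bound
$$\big|\mathbb E\,g'(x')g''(x'')(-1)^{\beta}\big|^2\le\mathbb E_{x''}\big(\mathbb E_{x'}\,g'(x')(-1)^{\beta}\big)^2\le2^{-s|X'|}.$$
Since $|X'|\ge|X|/3$, every function $F$ satisfies
$$|\mathbb E\chi F|\le2^{-s|X|/6}\|F\|_X. \tag{9}$$

**Correlation with polytopes.** Let $K$ be a $Z$-polytope. With probability at least $1-2Ne^{-\Lambda}\ge1/2$, a $Q^{-R}$-random set $X$ has between $4\Lambda$ and $16\Lambda$ elements in every row. By Theorem 6, some such $X$ satisfies $\mathbb E(F_X-1_K)^2\le32/Z$.

For this $X$ we have $w(X)\le4|X|/N$. The choices of $N$ and $s$ then give $\|F_X\|_X\le Z2^{s|X|/12}$. By (9),
$$|\mathbb E\chi1_K|\le\sqrt{32/Z}+Z2^{-s|X|/12}\le7/\sqrt Z. \tag{10}$$

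Given $n$, use (8) to choose $R=\Theta(\sqrt{\ln n/\ln\ln n})$ with $(s|I|)^2\le n$. Then $\ln Z=\Omega((\ln n/\ln\ln n)^{3/2})$. Padding $f$ with unused variables proves (a).

**Circuits.** The form $f$ is a sum of at most $(s|I|)^2$ products of two bits. It is therefore obtained from $\mathrm{IP}_n$ by substituting variables and zeros. Such substitutions preserve threshold gates, so it suffices to consider circuits for $f$.

We use the discriminator argument of [HMPST]. Suppose that $f$ or $1-f$ equals
$$1\Big\{\sum_{j\le k}1_{K_j}>\theta\Big\},$$
where the $K_j$ are $Z$-polytopes. We may take $\theta$ to be a half-integer with $|\theta|\le k+1$. The function $\chi\cdot(\sum_j1_{K_j}-\theta)$ has constant sign and absolute value at least $1/2$. Applying (10) to each $K_j$ and to the whole space gives
$$1/2\le(2k+1)\cdot7/\sqrt Z.$$

So a MAJ∘AND∘THR circuit for $f$ or $1-f$ either has top fan-in $\Omega(\sqrt Z)$, or has an AND gate with more than $Z$ distinct inputs. A top OR gate is a special case. The complement of an AND∘OR∘THR circuit is an OR∘AND∘THR circuit of the same size. This proves (b). ∎

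## 7. Proof of Theorem 2

We construct a generator for $m$-polytopes in $(\{0,1\}^s)^n$ for every $s$. Theorem 2 is the case $s=1$.

We use one published generator. A box is computed by a width-two read-once branching program over the alphabet $\{0,1\}^s$. By [Nis92, INW], there is therefore a polynomial-time generator into $(\{0,1\}^s)^k$ that fools every box with error $\eta$ and has seed length
$$O\big((s+\log(k/\eta))\log(2k)\big). \tag{11}$$

We may assume that $\ell$ exceeds a large constant, by increasing it if necessary. Put
$$R=\lceil(\ell\ln\ell)^{1/4}\rceil,\qquad N=2^R,\qquad t=\Big\lceil\frac{4\ell}{R\ln(3N)}\Big\rceil,\qquad T=NQ^R .$$
These parameters stay fixed throughout the recursion. By (4),
$$Z\ge e^{4\ell},\qquad\Lambda=O(\ell),\qquad\ln T+\ln B=O(R^3).$$
In particular $m,T\le Z$ and $N\ge4\Lambda^2$.

Call a distribution $\nu$ *$\kappa$-good* if $\nu(K)\le\mu(K)+\kappa$ for every $m$-polytope $K$. For $K=K(V_1,\dots,V_m)$, write $K_j=K(V_1,\dots,V_{j-1})$. Then
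$$1-1_K=\sum_{j\le m}1_{V_j}1_{K_j}. \tag{12}$$
Each summand is the indicator of an $m$-polytope. Hence a $\kappa$-good distribution fools $m$-polytopes with two-sided error at most $m\kappa$.

**Lemma 7.** Let $I$ have $N$ rows, each of size at most $Q^R$. There is an efficient rule that fills any set $X\subseteq I$ from a seed of length
$$s'=O(\Lambda^3(s+BN))$$
and has the following property. If $X$ is $Q^{-R}$-random, and the seed and the coordinates outside $X$ are independent and uniform, then the resulting distribution is $(19m^2/Z)$-good.

*Proof.* If $w(X)>\Lambda$, fill $X$ with zeros. This happens with probability at most $N2^{-\Lambda}\le1/Z$. Otherwise $|X|\le N\Lambda$, and we fill $X$ with the box generator, using an error $\eta$ chosen below.

Fix an $m$-polytope $K$. Apply Theorem 6 to each $K_j$, obtaining $F_{j,X}$. Apply Lemma 3(a) to $V_j$ with $M=2Z^2$, and let $V_j^-$ be the union of the cells contained in $V_j$. Then
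$$\mu(V_j\setminus V_j^-)\le1/Z,\qquad\|1_{V_j^-}\|_X\le(4Z^2)^{|X|}.$$
Define
$$U_X=\Big(1-\sum_j1_{V_j^-}F_{j,X}\Big)^2 .$$
This function is nonnegative and equals $1$ on $K$, so $U_X\ge1_K$. By (12),
$$\mathbb E_{X,x}U_X-\mu(K)=\mathbb E_{X,x}\Big(\sum_j\big(1_{V_j}1_{K_j}-1_{V_j^-}F_{j,X}\big)\Big)^2\le17m^2/Z.$$
The last step holds because each summand has mean square at most $1/Z+16/Z$.

If $w(X)\le\Lambda$, then submultiplicativity and $Rt\le\Lambda$ give
$$\|U_X\|_X\le2^{C\Lambda^2(s+BN)}$$
for an absolute constant $C$. Take $\eta=Z^{-1}2^{-C\Lambda^2(s+BN)}$. The box generator then changes the expectation of $U_X$ by at most $1/Z$. The three errors sum to at most $19m^2/Z$, and (11) gives the seed length. ∎

**Reducing the number of coordinates.** If $n\le T$, use $ns$ uniform bits. Otherwise divide the coordinates into $\lceil n/T\rceil$ batches of size $T$, adding dummy coordinates if needed. Arrange each batch in $N$ rows of size $Q^R$.

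For each batch, draw $d=\Lambda Q^R$ independent $Q^{-R}$-random subsets $X^1,\dots,X^d$. This takes $dTR\log_2Q\le T^3$ bits, which we call the *label* of the batch. Its $k$-th *slot* is
$$X^k\setminus(X^1\cup\dots\cup X^{k-1}).$$
Fill each slot by Lemma 7, using its own independent seed. Set any uncovered coordinates to zero. The total number of slots is
$$n'=d\lceil n/T\rceil\le2\Lambda n/N\le n/\sqrt N\le n/4 .$$

To analyze this, start from the uniform distribution and fill the slots one at a time. Condition on the other batches and on the earlier slots of the current batch, including their values. The next slot is a $Q^{-R}$-random subset of the remaining coordinates of the batch, so Lemma 7 applies. A batch has an uncovered coordinate with probability at most $Te^{-\Lambda}\le1/Z$. The output is therefore $(20nm^2/Z)$-good.

**Recursion.** With the labels fixed, each output coordinate depends on at most one slot seed. So the preimage of an $m$-polytope is an $m$-polytope in the product of the seed spaces. Likewise, with the slot seeds fixed, each output coordinate depends on one label, and the preimage is an $m$-polytope in the product of the label spaces.

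We may therefore generate the slot seeds by one recursive call, and the labels by a second, independent call. Each call has $n'$ coordinates of $\max\{s',T^3\}$ bits, and unused output is ignored.

If both calls are $\kappa'$-good, replacing first the seeds and then the labels shows that the result is $(20nm^2/Z+2\kappa')$-good. Since $n'\le n/4$, induction shows that the generator is $(40nm^2/Z)$-good. Its two-sided error is at most $40nm^3/Z\le\varepsilon$.

**Seed length.** The recursion has depth $D=O(\ell/R)$. At each level the number of calls doubles, and the length of a coordinate goes from $s$ to at most $O(\Lambda^3)(s+BN+T^3)$. The total seed length is at most
$$2^D\,T\,\Lambda^{O(D)}(s+BN+T^3)\le s\cdot\exp\Big(O\Big(R^3+\frac{\ell\ln\ell}{R}\Big)\Big)=s\cdot\exp\big(O((\ell\ln\ell)^{3/4})\big).$$
Every step takes time polynomial in $n$ and this quantity. ∎
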